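\documentclass[11pt,a4paper]{amsart}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lm}{Lemma}[section]
\newtheorem{pr}[lm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rank two elements and the Tits Alternative]{Rank two elements and the Tits Alternative for subgroups of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subgroup of a CAT$(0)$ group is virtually abelian or contains a nonabelian free group as soon as it contains one element of rank at most two. There is no assumption on the dimension of the space, on its flats, or on the other elements of the subgroup. In particular, in any counterexample to the Tits Alternative for CAT$(0)$ groups, every element of infinite order has rank at least three. The proof combines a ping-pong criterion valid in all ranks with a rigidity property of flats passing near a rank two axis.
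\end{abstract}

\maketitle

\section{Introduction}

A group is a \emph{CAT$(0)$ group} if it acts \emph{geometrically}, that is, properly and cocompactly by isometries, on a proper CAT$(0)$ space. A central open question \cite[Question 2.8]{Bes} asks whether such groups satisfy the \emph{Tits Alternative}: is each of their subgroups virtually abelian, unless it contains a nonabelian free group?

The classical source of free subgroups is an element of rank one. A subgroup containing a single such element is virtually cyclic or contains a nonabelian free group, whatever the rest of the space looks like. This rests on north--south dynamics at infinity \cite[Chapter III]{Bal}, which is lost once the axis bounds a flat half-plane. Here we establish the corresponding result in the next rank.

Let $g$ be an element of infinite order in a group acting geometrically on a CAT$(0)$ space. The lines parallel to an axis of $g$ form a convex subset $P=\R\times Y$. The \emph{rank} of $g$ is one plus the dimension of the Tits boundary of $P$. Thus $g$ has rank one if $Y$ is bounded. It has rank at most two if any two distinct points of $\partial Y$ make the angle $\pi$, as happens when $Y$ is a line, a tree, or any Gromov hyperbolic space.

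\begin{theorem}\label{thm:A}
Let $\Gamma$ act geometrically on a proper CAT$(0)$ space, and let $H$ be a subgroup of $\Gamma$ containing an infinite order element of rank at most two. Then $H$ is virtually abelian or contains a nonabelian free group.
\end{theorem}

The space may contain flats of any dimension, including flats that contain axes of other elements of $H$. We do not assume that the given axis lies in a periodic flat, or that the centraliser of the element is cocompact on $P$. Theorem~\ref{thm:A} is deduced from the following statement about the boundary.

\begin{theorem}\label{thm:B}
Let $\Gamma$ act geometrically on a proper CAT$(0)$ space $X$. Let $H\le\Gamma$ be a nonamenable subgroup without nonabelian free subgroups. If $H$ contains an infinite order element of rank at most two, then $H$ has a finite orbit in $\partial X$.
\end{theorem}

For manifolds, the hypothesis can be checked along one closed geodesic.

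\begin{cor}\label{cor:C}
Let $M$ be a closed Riemannian manifold of nonpositive sectional curvature, of any dimension. Suppose that a nontrivial element of $H\le\pi_1(M)$ is represented by a closed geodesic whose lift to the universal cover has at most two linearly independent parallel Jacobi fields. Then $H$ is virtually abelian or contains a nonabelian free group.
\end{cor}

For arbitrary subgroups we obtain a trichotomy.

\begin{cor}\label{cor:D}
Let $\Gamma$ act geometrically on a proper CAT$(0)$ space and let $H\le\Gamma$. Then $H$ is virtually abelian, or $H$ contains a nonabelian free group, or $H$ has elements of infinite order and all of them have rank at least three.
\end{cor}

We do not settle the Tits Alternative for all CAT$(0)$ groups: subgroups of the last kind remain out of reach. The results of Sections~\ref{sec:basic}--\ref{sec:pp} hold in every rank. The later sections use in an essential way that the Tits boundary of $P$ has dimension at most one.

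\subsection*{Related results}
The Tits Alternative was proved for groups acting geometrically on CAT$(0)$ cube complexes by Sageev and Wise \cite{SW}, and on $2$-dimensional CAT$(0)$ complexes by Osajda and Przytycki \cite{OP}. Duda \cite{Duda}, whose paper was our starting point, applied the latter result to $C(3)$--$T(6)$ groups and determined the torsion subgroups of small cancellation groups. Ji and Wu \cite{JW} treat visibility spaces. Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW} used random walks to prove that torsion subgroups of CAT$(0)$ groups are finite.

The closest earlier statement is in the preprint of Stadler \cite{Sta}, where the Tits Alternative is derived for spaces without $3$-flats. In such a space every element of infinite order has rank at most two \cite[Theorem C]{Kle}, so this is a special case of Corollary~\ref{cor:D}. Rank rigidity is the subject of recent preprints of Cavallucci, Lytchak and Stadler \cite{CLS1,CLS2}. It concerns the ambient group and does not describe subgroups, since every CAT$(0)$ group $\Gamma$ lies in the rank one group $\Gamma*\mathbb Z$. We use none of these preprints.

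Several ingredients are borrowed. We rely on the tracking theorem of Karlsson and Margulis \cite{KM} and on the $\pi$-convergence of Papasoglu and Swenson \cite{PS}. Studying closed invariant sets through the Tits metric goes back to Ballmann and Buyalo \cite{BB} and to Guralnik and Swenson \cite{GS}. The dynamics of one axial isometry was described by Ruane \cite{Rua}. Lemma~\ref{lm:harm} adapts a harmonic map argument of Izeki \cite{Ize}.

\subsection*{Idea of the proof of Theorem~\ref{thm:B}}
Let $\Lambda\subseteq\partial X$ be the support of the hitting measure of a symmetric random walk on $H$. Along a long word in suitably chosen elements, an angular error grows only slightly at each letter. The difficulty is that these errors may add up. We show that they can be corrected, and ping-pong can be played, whenever a closed invariant set skips some distance on the way between two points of $\Lambda$. So if $H$ has no free subgroups, there are no such gaps.

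Powers of the rank two element $g$ transport this property to $\partial P$, which is a union of arcs joining the endpoints $g^\pm$ of the axis. On the arcs fixed by $g$, cocompactness of the centraliser on $\Min(g)$ forces distance functions to have slopes $\pm1$. If $H$ has no finite orbit, these two facts imply that every point of $\partial X$ is antipodal to almost every point of $\Lambda$.

Finally, we take a typical $\eta\in\Lambda$ and move a point $\xi$ along an arc of $\Lambda\cap\partial P$ close to $g^+$. The midpoints between $\eta$ and $\xi$ have to jump from one side to the other, and at the jump there is a flat. Convexity prevents the axis of $g$ from drifting slowly away from this flat. Hence $g^+$ lies on its boundary circle and is not antipodal to $\eta$, a contradiction.

\subsection*{Structure of the paper}
Section~\ref{sec:basic} collects facts about boundaries. Section~\ref{sec:rw} introduces the set $\Lambda$, and Section~\ref{sec:pp} contains the ping-pong criterion. Sections~\ref{sec:par} and~\ref{sec:flats} study the geometry near a rank two axis and do not involve $H$. Theorem~\ref{thm:B} is proved in Section~\ref{sec:B}. Theorem~\ref{thm:A} and the corollaries are proved in Section~\ref{sec:A}.

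\section{Basic definitions}\label{sec:basic}

Our reference for CAT$(0)$ geometry is \cite{BH}. Throughout, $\Gamma$ acts geometrically on a proper CAT$(0)$ space $X$ with base point $o$. A \emph{flat} is an isometrically embedded Euclidean plane. Topological notions in $\partial X$ refer to the cone topology, in which $\partial X$ is compact and metrisable.

We write $\angle$ for the angular metric on $\partial X$, and $B(x,r)$ for closed balls, both in $X$ and in $(\partial X,\angle)$. Two boundary points are \emph{antipodal} if they make the angle $\pi$. We use the following facts from \cite[Chapter II.9]{BH}.

The function $\angle$ is lower semicontinuous on $\partial X\times\partial X$, so its closed balls are compact. The space $(\partial X,\angle)$ is CAT$(1)$. In particular, a ball of radius $\pi/2$ contains the geodesic between any two of its points that are not antipodal. If $r,r'$ are rays from a common point to $x,x'$, then
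\begin{equation}\label{eq:rays}
d(r(t),r'(t))/t\ \nearrow\ 2\sin\bigl(\angle(x,x')/2\bigr)\qquad\text{as }t\to\infty .
\end{equation}

Let $b_x$ be the Busemann function of $x\in\partial X$ vanishing at $o$. It is convex and $1$-Lipschitz, and it depends continuously on $x$. For a ray $r$ to $x'$ we have (see \cite[Section 3]{KLM})
\begin{equation}\label{eq:slope}
\lim_{t\to\infty} b_x(r(t))/t=-\cos\angle(x,x').
\end{equation}

A sequence of isometries $h_n$ is \emph{of type} $(\xi,\eta)\in\partial X\times\partial X$ if $h_no\to\xi$ and $h_n^{-1}o\to\eta$. The next lemma is the $\pi$-convergence of \cite{PS}.

\begin{lm}\label{lm:pi}
Let $(h_n)$ be of type $(\xi,\eta)$. If $x_n\to x$ and $h_nx_n\to x'$ in $\partial X$, then $\angle(x,\eta)+\angle(x',\xi)\le\pi$.
\end{lm}

\begin{proof}
The function $b_{h_nx_n}$ is convex on $[o,h_no]$. So its increment on the initial subsegment of length $T$ is at most its increment on the final one. In the limit this gives $b_{x'}(r_\xi(T))+b_x(r_\eta(T))\le0$, where $r_\xi,r_\eta$ are the rays from $o$ to $\xi,\eta$. Divide by $T$ and apply \eqref{eq:slope}.
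\end{proof}

The following observation is also standard; compare \cite[Section 3]{CM}.

\begin{lm}\label{lm:foot}
Let $C_n\subseteq X$ be closed convex sets, and suppose that the projections $p_n$ of $o$ to $C_n$ converge to $w\in\partial X$. If $x_n\in\partial C_n$ and $x_n\to x$, then $\angle(x,w)\le\pi/2$.
\end{lm}

\begin{proof}
Every point of $C_n$ is at least as close to $p_n$ as to $o$, so $b_{x_n}(p_n)\le0$. By convexity, $b_{x_n}\le0$ on $[o,p_n]$. Hence $b_x\le0$ on the ray from $o$ to $w$, and \eqref{eq:slope} applies.
\end{proof}

For $\xi,\eta\in\partial X$ put
\[
E(\xi,\eta)=B(\xi,\pi/2)\cap B(\eta,\pi/2).
\]
By lower semicontinuity of $\angle$, an open set containing $E(\xi,\eta)$ also contains $E(\xi',\eta')$ for all $(\xi',\eta')$ near $(\xi,\eta)$. For antipodal $\xi,\eta$ put
\[
S(\xi,\eta)=\{x\in\partial X:\angle(\xi,x)+\angle(x,\eta)=\pi\}.
\]

\begin{lm}\label{lm:lines}
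Let $\xi,\eta$ be antipodal.
\begin{enumerate}[(a)]
\item If a line joins $\xi$ to $\eta$, then the boundary of its parallel set is $S(\xi,\eta)$.
\item If no line joins them, then $S(\xi,\eta)\subseteq B(w,\pi/2)$ for some $w\in\partial X$.
\end{enumerate}
\end{lm}

\begin{proof}
The function $\psi=b_\xi+b_\eta$ is convex. By \eqref{eq:slope} it is nonincreasing along every ray ending in $S(\xi,\eta)$. Suppose that $\psi$ attains its minimum at $y$. Then $b_\eta$ grows with unit speed along the ray from $y$ to $\xi$, so $y$ lies on a line from $\eta$ to $\xi$. Conversely, every point of such a line minimises $\psi$, by the triangle inequality.

In case (a), the parallel set is therefore the set of minima of $\psi$, and its boundary contains $S(\xi,\eta)$. The other inclusion follows from the product structure of the parallel set. In case (b), the sublevel sets of $\psi$ leave every compact set, and each has $S(\xi,\eta)$ in its boundary. Apply Lemma~\ref{lm:foot}.
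\end{proof}

\begin{lm}\label{lm:cent}
Let $T\subseteq\Gamma$ be finite and $R\ge0$. The centraliser of $T$ acts cocompactly on the closed convex set $C=\{y\in X: d(y,ty)\le R\text{ for all }t\in T\}$. In particular, the centraliser of $g\in\Gamma$ acts cocompactly on $\Min(g)$.
\end{lm}

\begin{proof}
This is the usual argument; see \cite{Rua}. Let $K$ be compact with $\Gamma K=X$. For $y\in C$ choose $k_y\in\Gamma$ with $k_yy\in K$. By properness, the tuples $(k_ytk_y^{-1})_{t\in T}$ take finitely many values, realised by $k_1,\dots,k_m$, say. For each $y$, some $k_i^{-1}k_y$ centralises $T$, and it moves $y$ into $k_i^{-1}K$.
\end{proof}

\section{Random walks}\label{sec:rw}

In this section and the next, $H\le\Gamma$ is nonamenable. Fix a symmetric probability measure $\mu$ on $H$ such that $\mu(h)>0$ for all $h$ and $\sum_h\mu(h)d(o,ho)^2<\infty$. Let $w_n$ be the right random walk with step distribution $\mu$. By the subadditive ergodic theorem, $d(o,w_no)/n$ converges almost surely and in $L^1$ to a constant $\lambda$.

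By Kesten's theorem \cite{Kes} there is $\rho<1$ with $\mu^{*n}(h)\le\rho^n$ for all $h$ and $n$. Since the orbits of $\Gamma$ grow at most exponentially, $\lambda>0$. The theorem of Karlsson and Margulis \cite{KM} then says that almost surely there is a ray $r$ from $o$ with
\begin{equation}\label{eq:KM}
d(w_no,r(\lambda n))/n\to0 .
\end{equation}
Let $\omega$ be the endpoint of $r$, let $\nu$ be the law of $\omega$, and let $\Lambda$ be the support of $\nu$. We have $\nu=\sum_h\mu(h)h_*\nu$, so $\Lambda$ is $H$-invariant.

\begin{pr}\label{pr:Lambda}
\begin{enumerate}[(a)]
\item Almost every pair in $\Lambda\times\Lambda$, with respect to $\nu\otimes\nu$, is antipodal.
\item For all $\xi,\eta\in\Lambda$ there is a sequence in $H$ of type $(\xi,\eta)$.
\end{enumerate}
\end{pr}

\begin{proof}
Let $w_n'$ be an independent copy of the walk, with ray $r'$ and endpoint $\omega'$. Both $w_n^{-1}w_n'$ and $h_n=w_n(w_n')^{-1}$ have law $\mu^{*2n}$. So along a subsequence, almost surely,
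\[
d(w_no,w_n'o)/n\to2\lambda\quad\text{and}\quad d(o,h_no)/n\to2\lambda .
\]
The first limit, together with \eqref{eq:KM} and \eqref{eq:rays}, gives $\angle(\omega,\omega')=\pi$.

The side lengths of the triangle $(o,w_no,h_no)$, divided by $n$, tend to $\lambda,\lambda,2\lambda$. Its comparison angle at $o$ thus tends to $0$, and $h_no\to\omega$. In the same way $h_n^{-1}o\to\omega'$. The set of pairs for which (b) holds is closed, and we have just shown that it has full measure.
\end{proof}

For $x\in\partial X$ define
\[
\varphi(x)=\sup_{\eta\in\Lambda}\angle(x,\eta).
\]
This function is $H$-invariant, lower semicontinuous, and $1$-Lipschitz for $\angle$. Since $\Lambda$ contains an antipodal pair, $\varphi\ge\pi/2$ everywhere, and $\varphi=\pi$ at some point of $\Lambda$.

\begin{lm}\label{lm:near}
Let $A\subseteq\partial X$ be closed and $H$-invariant. If $\varphi(x)\ge\pi-\beta$ for some $x\in A$, then $A$ meets $B(\xi,\beta)$ for every $\xi\in\Lambda$.
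\end{lm}

\begin{proof}
Choose $\eta\in\Lambda$ with $\angle(x,\eta)>\pi-\beta-\eps$, and apply to $x$ a sequence of type $(\xi,\eta)$. By Lemma~\ref{lm:pi}, the set $A$ meets $B(\xi,\beta+\eps)$. Let $\eps\to0$ and use compactness.
\end{proof}

The remaining two lemmas concern the extreme values of $\varphi$.

\begin{lm}\label{lm:01}
If $\varphi\equiv\pi$, then each $x\in\partial X$ is antipodal to $\nu$-almost every point.
\end{lm}

\begin{proof}
The function $u(x)=\int\angle(x,\eta)\,d\nu(\eta)$ is lower semicontinuous by Fatou's lemma, and it satisfies $u(x)=\sum_h\mu(h)u(h^{-1}x)$. Hence it attains its minimum $u_0$, on an $H$-invariant set. Let $x$ be a point of this set.

The conditional expectation of $\angle(x,\omega)$ given the first $n$ steps is $u(w_n^{-1}x)=u_0$. By martingale convergence, $\angle(x,\omega)=u_0$ almost surely. The open set $\{\eta:\angle(x,\eta)>u_0\}$ is thus null, so it misses $\Lambda$. Therefore $u_0\ge\varphi(x)=\pi$.
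\end{proof}

Each $g\in\Gamma$ of infinite order has an axis \cite[II.6.10]{BH}. We denote its attracting and repelling endpoints by $g^+$ and $g^-$.

\begin{lm}\label{lm:harm}
Suppose that $H$ fixes no point of $\partial X$ and that $Q=\{x:\varphi(x)=\pi/2\}$ is nonempty. Then $Q$ has a nonempty $H$-invariant subset which lies in $S(g^+,g^-)$ for every $g\in H$ of infinite order.
\end{lm}

\begin{proof}
The function $e(y)=\sum_h\mu(h)d(y,hy)^2$ is convex and continuous. Its sublevel sets are bounded, since the endpoint of a ray in one of them would be fixed by $H$. Let $y$ be a minimum of $e$.

For $y'\in X$ let $y''$ be the midpoint of $[y,y']$. Convexity of the metric gives $2d(y'',hy'')^2\le d(y',hy)^2+d(y,hy')^2$. As $\mu$ is symmetric, it follows that
\[
\sum_h\mu(h)d(y',hy)^2\ge e(y'')\ge e(y)=\sum_h\mu(h)d(y,hy)^2 .
\]
Let $y'$ move from $y$ along the ray to $x\in\partial X$. The first variation formula \cite[II.3.6]{BH} yields $\sum_h\mu(h)d(y,hy)\cos\angle_y(x,hy)\le0$. On the other hand, the law of cosines gives
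\begin{equation}\label{eq:cos}
b_x(q)-b_x(y)\ge-d(y,q)\cos\angle_y(x,q)\qquad(q\ne y).
\end{equation}
Consequently the continuous function $\Delta(x)=\sum_h\mu(h)(b_x(hy)-b_x(y))$ is nonnegative. If $\Delta(x)=0$, then equality holds in \eqref{eq:cos} for every $q=hy\ne y$. By convexity and \eqref{eq:cos}, the function $b_x$ is then affine on every segment $[y,hy]$.

The set $Q$ is compact and invariant, so it carries a $\mu$-stationary probability measure $m$. The support $Q_0$ of $m$ is invariant. By stationarity and the cocycle identity for Busemann functions,
\[
\int\Delta\,dm=\int\mathbb E\,\frac{b_x(w_ny)-b_x(y)}{n}\,dm(x)\qquad\text{for all }n\ge1 .
\]
By \eqref{eq:slope}, \eqref{eq:KM} and uniform integrability, the right side tends to $-\lambda\int\mathbb E\cos\angle(x,\omega)\,dm(x)\le0$. So $\Delta$ vanishes on $Q_0$.

Let $x\in Q_0$. Since $g^nx\in Q_0$, the function $b_x$ is affine on $[g^{-n}y,g^ny]$. The midpoints of these segments stay bounded, hence so does $b_x(g^ny)+b_x(g^{-n}y)$. By \eqref{eq:slope} we get $\cos\angle(x,g^+)+\cos\angle(x,g^-)=0$.
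\end{proof}

\section{Ping-pong}\label{sec:pp}

\begin{pr}\label{pr:nogap}
Suppose that $H$ has no nonabelian free subgroup. Let $A\subseteq\partial X$ be closed and $H$-invariant, and let $0\le\beta<\pi/2$ be such that $\varphi\ge\pi-\beta$ at some point of $A$. Then
\[
A\cap B(\xi,\theta)\cap B(\eta,\pi-\theta)\ne\emptyset
\]
for all $\xi,\eta\in\Lambda$ and $\theta\in[\beta,\pi-\beta]$. In particular, this holds for $A=\Lambda$ and all $\theta\in[0,\pi]$.
\end{pr}

\begin{proof}
It suffices to treat $0<\theta<\pi/2$. The other values follow by compactness and by exchanging $\xi$ and $\eta$.

Suppose that the intersection is empty. This is an open condition on $(\xi,\eta)$, so by Proposition~\ref{pr:Lambda}(a) we may assume that $\xi$ and $\eta$ are antipodal. The compact set $A\cap B(\xi,\theta)$ is nonempty by Lemma~\ref{lm:near}, and $\angle(\cdot,\eta)$ attains its minimum on it. So there is $0\le\theta'<\theta$ with
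\begin{equation}\label{eq:gain}
\angle(x,\eta)\ge\pi-\theta'\qquad\text{for all }x\in A\cap B(\xi,\theta).
\end{equation}

Choose pairwise antipodal points $p_1,\dots,p_4\in\Lambda$. Choose also sequences in $H$: a sequence $(u_{i,n})_n$ of type $(p_i,\eta)$ for each $i$, and a sequence $(v_n)$ of type $(\xi,\xi)$. The compact sets $K_i=A\cap B(p_i,\theta')$ are pairwise disjoint. They are nonempty by \eqref{eq:gain} and Lemma~\ref{lm:pi}. For $j\ne i$ we have $\angle(\cdot,p_j)\ge\pi-\theta'$ on $K_i$. Hence the sets $K_i$ have pairwise disjoint compact neighbourhoods $N_i$ in $A$ such that
\[
\angle(x,p_j)>\pi-\theta\qquad\text{for }x\in N_i,\ j\ne i .
\]
We claim that, for all large $n$,
\begin{equation}\label{eq:pp}
u_{i,n}\,v_n^{\pm1}\,u_{j,n}^{-1}\,N_k\subseteq N_i\qquad\text{whenever }k\ne j .
\end{equation}
Otherwise we may fix $i,j,k$ and the sign, and find points $x_n\in N_k$ violating \eqref{eq:pp} along a subsequence. Passing to a further subsequence, we get limits in $A$:
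\[
x_n\to x,\quad u_{j,n}^{-1}x_n\to x',\quad v_n^{\pm1}u_{j,n}^{-1}x_n\to x'',\quad u_{i,n}v_n^{\pm1}u_{j,n}^{-1}x_n\to x''' .
\]
We apply Lemma~\ref{lm:pi} three times. First, $\angle(x,p_j)>\pi-\theta$ gives $\angle(x',\eta)<\theta$, and so $\angle(x',\xi)>\pi-\theta$. Second, this gives $\angle(x'',\xi)<\theta$, and so $\angle(x'',\eta)\ge\pi-\theta'$ by \eqref{eq:gain}. Third, we obtain $x'''\in K_i$. As $N_i$ is a neighbourhood of $K_i$, this is a contradiction.

Fix a large $n$ and put $a=u_{1,n}v_nu_{2,n}^{-1}$ and $b=u_{3,n}v_nu_{4,n}^{-1}$. Assign the sets $N_1,N_2,N_3,N_4$ to the letters $a,a^{-1},b,b^{-1}$, in this order. By \eqref{eq:pp}, a letter maps into its own set each of the three sets not assigned to its inverse. Thus every nontrivial reduced word maps some $N_k$ into a different $N_i$, and $a,b$ freely generate a free group.
\end{proof}

\section{The parallel set of a rank two element}\label{sec:par}

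In this section and the next, $g\in\Gamma$ is an infinite order element of rank at most two, with unit speed axis $c$. We take $o=c(0)$ and write the parallel set of $c$ as $P=\R\times Y$, with $c(t)=(t,y_0)$. The element $g$ acts on $\R$ by a translation, and on $Y$ by an isometry fixing $y_0$.

Put $\Sigma=\partial P$. By Lemma~\ref{lm:lines}, $\Sigma=S(g^+,g^-)$. This is the suspension of $\partial Y$, with \emph{poles} $g^\pm$. We write its points as $(s,z)$, where $z\in\partial Y$ and the \emph{latitude} $s\in[0,\pi]$ is the angle to $g^+$. The arc $\{(s,z):0\le s\le\pi\}$ is called the \emph{meridian} $z$. It is \emph{fixed} if $gz=z$. The assumption on the rank means that
\begin{equation}\label{eq:sigma}
\angle((s,z),(t,z))=|s-t|,\qquad \angle((s,z),(t,z'))=\pi-|s+t-\pi|\quad\text{for }z\ne z'.
\end{equation}
Replacing $g$ by $g^{-1}$ replaces the latitude $s$ by $\pi-s$.

\begin{lm}\label{lm:retract}
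\begin{enumerate}[(a)]
\item For $x\in\partial X$, every accumulation point of $g^{-n}x$, as $n\to+\infty$, lies in $\Sigma$ and has latitude $\angle(x,g^+)$.
\item Let $A\subseteq\partial X$ be closed and $g$-invariant, and let $x\in A$. Then there is $x'\in A\cap\Sigma$ with $\angle(x',\xi)\le\angle(x,\xi)$ for all $\xi\in\Sigma$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) By convexity and \eqref{eq:slope}, an accumulation point $x'$ satisfies $b_{x'}(c(t))=-t\cos\angle(x,g^+)$ for all $t\in\R$. Apply \eqref{eq:slope} to both halves of $c$.

(b) The isometries of $Y$ fixing $y_0$ form a compact group. So there are $n_k\to\infty$ with $g^{-n_k}\xi\to\xi$ for all $\xi\in\Sigma$. Take an accumulation point $x'$ of $g^{-n_k}x$ and use lower semicontinuity.
\end{proof}

Call a real function on an interval \emph{V-shaped} if it has the form $s\mapsto\max(k-s,k'+s)$ with $k,k'\in[-\infty,\infty)$. Equivalently, it is continuous and convex, with slopes $\pm1$. This property is local, and it passes to finite-valued suprema. A V-shaped function has no interior local maximum. In particular it is not constant on any nondegenerate subinterval.

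\begin{lm}\label{lm:V}
Let $z$ be a fixed meridian, let $x\in\partial X$, and put $f(s)=\angle((s,z),x)$. Then $f$ is V-shaped on every interval on which $0<f<\pi$.
\end{lm}

\begin{proof}
The ray $[y_0,z)$ is fixed by $g$, so the half-plane $\Pi=\R\times[y_0,z)$ lies in $\Min(g)$. Identify $\Pi$ with the closed upper half-plane, and put $e_s=(\cos s,\sin s)$. The function $N(v)=\lim_{t\to\infty}b_x(tv)/t$ is convex and positively homogeneous on $\Pi$, and $N(e_s)=-\cos f(s)$.

Let $s\in(0,\pi)$ be such that $0<f(s)<\pi$ and $N$ is differentiable at $e_s$. The latter excludes only countably many values of $s$. By convexity,
\[
b_x(ne_s+v)-b_x(ne_s)\to dN_{e_s}(v)\qquad\text{for all }v\in\R^2 .
\]
By Lemma~\ref{lm:cent} there are elements $k_n$ centralising $g$ such that the points $k_n(ne_s)$ stay bounded. These elements fix $g^\pm$ and preserve $P$ and its splitting. Along a subsequence, $k_n\Pi$ converges to a flat $F=\R\times\gamma\subseteq P$ and $k_nx$ converges to a point $x'$. The function $b_{x'}$ is affine on $F$, with gradient of norm $|dN_{e_s}|$.

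As $b_{x'}$ is affine on a line parallel to $c$, we have $x'\in\Sigma$. As it is affine on $\{0\}\times\gamma$, the angles from $x'$ to $(\pi/2,\gamma^+)$ and $(\pi/2,\gamma^-)$ add up to $\pi$, where $\gamma^\pm$ are the endpoints of $\gamma$. By \eqref{eq:sigma} this forces $x'\in\partial F$. So the gradient has norm one, that is,
\[
\cos^2f(s)+f'(s)^2\sin^2f(s)=1 .
\]
Thus $f'(s)=\pm1$.

On an interval where $0<f<\pi$, convexity of $N$ implies that $f$ has one-sided derivatives, that they are the one-sided limits of $f'$, and that they can only jump upwards. Since they take only the values $\pm1$, the function $f$ is V-shaped there.
\end{proof}

\begin{lm}\label{lm:vis}
\begin{enumerate}[(a)]
\item Any two distinct points of $\partial Y$ are joined by a line in $Y$. The lines whose pairs of endpoints lie in a given compact set of distinct pairs all meet a common ball.
\item For every $R_0$ there is $R_1=R_1(R_0)\ge R_0$ such that every line in $Y$ parallel to a line meeting $B(y_0,R_0)$ meets $B(y_0,R_1)$.
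\end{enumerate}
\end{lm}

\begin{proof}
Distinct points of $\partial Y$ are at infinite Tits distance in $\partial Y$, so they are joined by a line \cite[II.9.21]{BH}. Suppose that a sequence of lines leaves every ball while their endpoints converge to $z$ and $z'$. By Lemma~\ref{lm:foot}, some $w\in\partial Y$ is within $\pi/2$ of both, and so $z=w=z'$. This proves (a). The lines meeting $B(y_0,R_0)$ have their endpoints in a compact set of distinct pairs, so (b) follows from (a).
\end{proof}

\section{Flats near the axis}\label{sec:flats}

The goal of this section is Proposition~\ref{pr:flip}, which supplies the final contradiction in the proof of Theorem~\ref{thm:B}. We repeatedly use the following remark.

\begin{lm}\label{lm:close}
Let $\sigma_n$ be geodesic segments contained in a fixed metric neighbourhood of $c$, and let $q_n\in\sigma_n$ be points whose distances to the endpoints of $\sigma_n$ tend to infinity. Then $d(q_n,P)\to0$.
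\end{lm}

\begin{proof}
Translate by powers of $g$ so that the points $q_n$ stay bounded. Every limit of the segments is then a line parallel to $c$, which lies in $P$.
\end{proof}

By the \emph{$Y$-coordinate} of a point of $X$ we mean the $Y$-coordinate of its projection to $P$.

\begin{lm}\label{lm:tilt}
For every $R_0$ there is $\delta_1>0$ with the following property. Let $\gamma\subseteq Y$ be a line meeting $B(y_0,R_0)$, and let $l$ be a line in $F=\R\times\gamma$ with an endpoint $(\delta,\gamma^+)$, where $0<\delta<\delta_1$. Then the boundary of the parallel set of $l$ in $X$ is $\partial F$.
\end{lm}

\begin{proof}
Suppose that there are counterexamples $\gamma_n,l_n,F_n$ with $\delta_n\to0$. We may assume that $\gamma_n(0)\in B(y_0,R_0)$ and $\gamma_n\to\gamma$. Fix $R>R_0+R_1(R_0)$.

The distance to $F_n$ is constant on each line parallel to $l_n$, and it is unbounded on the parallel set. So some line $l_n'$ parallel to $l_n$ is at distance exactly $R$ from $F_n$. It projects isometrically onto a line in $F_n$ parallel to $l_n$ \cite[II.2.12]{BH}. For $u\in\R$ let $q_n(u)\in l_n'$ be the point whose projection to $F_n$ has $Y$-coordinate $\gamma_n(u)$. This parametrises $l_n'$ with constant speed $1/\sin\delta_n\to\infty$, and $d(q_n(u),c)\le R+R_0+|u|$. By Lemma~\ref{lm:close}, $d(q_n(u),P)\to0$ for every $u$.

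Along a subsequence, the $Y$-coordinates of $q_n(u)$ therefore converge to a constant speed geodesic $a\colon\R\to Y$ with
\[
d(a(u),\gamma(u))=d(a(u),\gamma)=R\qquad\text{for all }u .
\]
So $a$ is a line parallel to $\gamma$ that misses $B(y_0,R_1)$. This contradicts Lemma~\ref{lm:vis}(b).
\end{proof}

The next lemma says that the axis cannot leave a flat slowly.

\begin{lm}\label{lm:drift}
For every $R_0$ there is $\delta_2>0$ such that the following holds. If a flat $F\subseteq X$ meets $B(o,R_0)$ and $\partial F$ meets $B(g^+,\delta_2)$, then $g^+\in\partial F$.
\end{lm}

\begin{proof}
Suppose that flats $F_n$ meet $B(o,R_0)$, that $\partial F_n$ meets $B(g^+,\eps_n)$ with $\eps_n\to0$, and that $g^+\notin\partial F_n$. The convex functions $d_n(t)=d(c(t),F_n)$ are then unbounded as $t\to\infty$. The distance to $F_n$ does not increase along a ray ending in $\partial F_n$. So \eqref{eq:rays} gives
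\begin{equation}\label{eq:slow}
d_n(t+s)\le d_n(t)+\eps_ns\qquad(s\ge0).
\end{equation}
Fix $R>R_1(R_0)$ and let $t_n>0$ satisfy $d_n(t_n)=R$. Then $t_n\ge(R-R_0)/\eps_n$.

Let $\sigma_n\subseteq F_n$ be the segment from the projection of $c(0)$ to the projection of $c(t_n)$. It lies in the $R$-neighbourhood of $c$. Put $T_n=\eps_n^{-1/2}$, so that $T_n\to\infty$, $\eps_nT_n\to0$ and $T_n/t_n\to0$. Let $\sigma_n'$ be obtained from $\sigma_n$ by removing a piece of length $T_n$ at each end. For $\tau\in[0,1]$ and $u\in\R$, define $q_n(\tau,u)\in F_n$ as follows: go the fraction $\tau$ of the way along $\sigma_n'$, and then the signed distance $u$ perpendicularly in $F_n$. Let $m_n(\tau,u)$ be the $Y$-coordinate of $q_n(\tau,u)$.

Lemma~\ref{lm:close}, applied to parallel translates of $\sigma_n$ in $F_n$, shows that $d(q_n(\tau,u),P)\to0$. Hence, along a subsequence, $m_n$ converges pointwise to a map $m\colon[0,1]\times\R\to Y$, and each $m(\cdot,u)$ is a constant speed geodesic. Moreover,
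\begin{equation}\label{eq:const}
d(m(\tau,u),m(\tau,u'))=|u-u'| .
\end{equation}
Indeed, after applying powers of $g$, the translates of $\sigma_n$ through $q_n(\tau,u)$ and $q_n(\tau,u')$ subconverge to two lines parallel to $c$, at distance $|u-u'|$ from each other. In particular, $m(0,\cdot)$ and $m(1,\cdot)$ are lines in $Y$.

These two lines are parallel. To see this, recall \cite[Corollary 2.5]{Stu} that constant speed geodesics $\alpha,\alpha'$ on $[0,1]$ in a CAT$(0)$ space, of lengths $L$ and $L'$, satisfy
\[
d(\alpha(\tfrac12),\alpha'(\tfrac12))^2\le\tfrac12d(\alpha(0),\alpha'(0))^2+\tfrac12d(\alpha(1),\alpha'(1))^2-\tfrac14(L-L')^2 .
\]
Together with \eqref{eq:const}, this shows that $d(m(0,u),m(1,u))$ does not depend on $u$.

The distance to $c$ is convex on $\sigma_n$, at most $R_0$ at its start and at most $R$ at its end. Since $T_n/t_n\to0$, we get $d(y_0,m(0,0))\le R_0$.

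On the other hand, fix $u$ and let $(t_n',m_n(1,u))$ be the projection of $q_n(1,u)$ to $P$. Then $|t_n'-t_n|\le T_n+R+|u|$. So $d_n(t_n')\ge R-o(1)$, by \eqref{eq:slow} if $t_n'\le t_n$ and by convexity otherwise. As $q_n(1,u)\in F_n$, it follows that $d(y_0,m(1,u))\ge R$. This holds for all $u$, contrary to Lemma~\ref{lm:vis}(b).
\end{proof}

\begin{pr}\label{pr:flip}
For every $R_0$ there is $\delta_0=\delta_0(R_0)>0$ for which the following situation is impossible. A line $\gamma\subseteq Y$ meets $B(y_0,R_0)$, a number $\delta\in(0,\delta_0)$ lies in an open interval $I\subseteq(0,\pi)$, and sequences $\eta_n\in\partial X$ and $z_n\in\partial Y$ satisfy:
\begin{enumerate}[(i)]
\item $\eta_n\to(\pi-\delta,\gamma^-)$ and $z_n\to\gamma^+$;
\item $\eta_n$ is antipodal to $g^+$, and to $(s,z_n)$ for all $s\in I$;
\item the set $E_n(s)=E(\eta_n,(s,z_n))$ is nonempty for all $s\in I$.
\end{enumerate}
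\end{pr}

\begin{proof}
Let $R_1=R_1(R_0)$ and $\delta_0=\min\{\delta_1(R_0),\delta_2(R_1+1)\}$, and suppose that the situation occurs. Put $F=\R\times\gamma$, $\zeta^-=(\pi-\delta,\gamma^-)$ and $\zeta^+=(\delta,\gamma^+)$. By Lemmas~\ref{lm:lines}(a) and~\ref{lm:tilt}, the set $E(\zeta^-,\zeta^+)$ consists of two antipodal points $x^+,x^-\in\partial F$. For $s\ne\delta$ near $\delta$, let $w(s)$ be the midpoint of $\zeta^-$ and $(s,\gamma^+)$. We choose the signs so that $w(\delta\pm\eps)\to x^\pm$ as $\eps\searrow0$. Take compact neighbourhoods $V^\pm$ of $x^\pm$ such that
\begin{equation}\label{eq:sep}
\angle(v,v')>\pi/2\qquad\text{for all }v\in V^+,\ v'\in V^- .
\end{equation}

\emph{Step 1: the midpoints jump.} Let $\eps>0$ be small. For all large $n$ we have $E_n(s)\subseteq V^+\cup V^-$ whenever $|s-\delta|\le\eps$. The set $E(\zeta^-,(\delta+\eps,\gamma^+))$ also lies in the union of the interiors of $V^+$ and $V^-$. By convexity of balls, each of its points is within $\pi/2$ of $w(\delta+\eps)\in V^+$. So it lies in the interior of $V^+$, and $E_n(\delta+\eps)\subseteq V^+$ for large $n$. Likewise $E_n(\delta-\eps)\subseteq V^-$.

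Consider the two sets of $s\in[\delta-\eps,\delta+\eps]$ for which $E_n(s)$ meets $V^+$, respectively $V^-$. They are closed, and by (iii) they are nonempty and cover the interval. So they intersect. Letting $\eps$ tend to $0$ slowly, we obtain $s_n\to\delta$ with $E_n(s_n)\subseteq V^+\cup V^-$, and points $x_n^\pm\in E_n(s_n)\cap V^\pm$. Put $\xi_n=(s_n,z_n)$. Then $\xi_n\to\zeta^+$ and $x_n^\pm\to x^\pm$.

\emph{Step 2: a jump produces a flat.} Suppose that no line joins $\eta_n$ to $\xi_n$. The point given by Lemma~\ref{lm:lines}(b) then lies in $E_n(s_n)\subseteq V^+\cup V^-$ and is within $\pi/2$ of both $x_n^+$ and $x_n^-$. This contradicts \eqref{eq:sep}.

So there is such a line. Its parallel set is $\R\times Y_n$, and $\partial Y_n=E_n(s_n)$ by Lemma~\ref{lm:lines}(a). No path in $\partial Y_n$ connects $x_n^+$ to $x_n^-$, so these points are joined by a line in $Y_n$ \cite[II.9.21]{BH}. This gives a flat $F_n\subseteq X$ with $\eta_n,\xi_n,x_n^+,x_n^-\in\partial F_n$.

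\emph{Step 3: the flat passes near $o$.} No point is within $\pi/2$ of all four points $\zeta^\pm,x^\pm$. So by Lemma~\ref{lm:foot}, a subsequence of $F_n$ converges to a flat $F'$. Its boundary contains these four points and hence equals $\partial F$. Thus $F'=\R\times\gamma'\subseteq P$, with $\gamma'$ parallel to $\gamma$. By Lemma~\ref{lm:vis}(b), the flat $F_n$ meets $B(o,R_1+1)$ for large $n$ in the subsequence.

For such $n$ we also have $\angle(g^+,\xi_n)=s_n<\delta_0$, so $g^+\in\partial F_n$ by Lemma~\ref{lm:drift}. Now $g^+$ and $\xi_n$ are distinct points of the round circle $\partial F_n$, and both are antipodal to its point $\eta_n$. This is impossible.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

Let $H\le\Gamma$ be nonamenable, without nonabelian free subgroups, and let $g\in H$ be an infinite order element of rank at most two. Throughout this section we assume, for a contradiction, that $H$ has no finite orbit in $\partial X$. We keep the notation of the previous sections and put $L=\Lambda\cap\Sigma$. We begin with three consequences of what has been proved.

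\begin{enumerate}[(F1)]
\item \emph{If $A$ and $\beta$ are as in Proposition~\ref{pr:nogap}, then $A\cap\Sigma\cap B(\xi,\theta)\cap B(\eta,\pi-\theta)\ne\emptyset$ for all $\xi,\eta\in L$ and $\theta\in[\beta,\pi-\beta]$.} This follows from Lemma~\ref{lm:retract}(b).
\item \emph{The largest latitude in $L$ is $\varphi(g^+)$, and the smallest is $\pi-\varphi(g^-)$.} This follows from Lemma~\ref{lm:retract}(a) and the compactness of $L$.
\item \emph{On a fixed meridian, $\varphi$ is V-shaped on every interval on which $\varphi<\pi$.} Indeed, $\varphi\ge\pi/2$, so near a given point $\zeta$ only those $\eta\in\Lambda$ with $\angle(\zeta,\eta)>\pi/4$ contribute to the supremum. Lemma~\ref{lm:V} applies to each of them.
\end{enumerate}

\begin{lm}\label{lm:Q}
We have $\varphi>\pi/2$ everywhere.
\end{lm}

\begin{proof}
Let $Q=\{\varphi=\pi/2\}=\bigcap_{\eta\in\Lambda}B(\eta,\pi/2)$. It suffices to show that $Q\cap\Sigma$ is finite: if $Q$ were nonempty, Lemma~\ref{lm:harm} would then give a finite orbit.

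Suppose that $Q\cap\Sigma$ has two distinct points that are not antipodal. By convexity, $Q$ contains a nondegenerate arc of a meridian $z$, and by (F3) this meridian is not fixed. So $Q$ contains $(s,z)$ and $(s,gz)$ for some $s\ne\pi/2$. After possibly inverting $g$, we have $0<s<\pi/2$. By \eqref{eq:sigma}, a point of $\Sigma$ within $\pi/2$ of both has latitude at most $\pi/2-s$. Then (F2) gives $\varphi(g^+)<\pi/2$, which is impossible.

So the points of $Q\cap\Sigma$ are pairwise antipodal. If there are three of them, they all have latitude $\pi/2$, and \eqref{eq:sigma} shows that $L\subseteq\{g^+,g^-\}$. By (F2), both poles lie in $L$. But then (F1) with $A=\Lambda$ gives further points of $L$. Hence $Q\cap\Sigma$ has at most two points.
\end{proof}

\begin{lm}\label{lm:anti}
The set $L$ contains an antipodal pair of latitudes $a$ and $\pi-a$, with $a<\pi/2$.
\end{lm}

\begin{proof}
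Suppose not. Put $a_\pm=\pi-\varphi(g^\pm)$. By Lemma~\ref{lm:Q}, $a_\pm<\pi/2$, and we may assume that $a_+\ge a_-$. By (F2) there are $\xi,\eta\in L$ of latitudes $a_-$ and $\pi-a_+$. They are not the two poles, so $a_+>0$. Let $z$ be the meridian of $\eta$. If $a_+=a_-$, then $\xi$ is antipodal neither to $\eta$ nor to $g\eta$. So in that case $\xi$ lies on $z$, and $z$ is fixed.

Let $s_1\ge0$ be the largest number such that $\varphi(s,z)=\pi-a_+-s$ for all $s\in[0,s_1]$, and put $\beta=a_++s_1$. By Lemma~\ref{lm:Q}, $\beta<\pi/2$. Let $\eps>0$ be small, and apply (F1) to $A=\{\varphi\le\pi-\beta\}$. We get $x\in\Sigma$ with
\begin{equation}\label{eq:x}
\varphi(x)\le\pi-\beta,\qquad\angle(x,\xi)\le\beta+\eps,\qquad\angle(x,\eta)\le\pi-\beta-\eps .
\end{equation}
By the last two inequalities, the latitude $s$ of $x$ satisfies
\begin{equation}\label{eq:s}
s_1+\eps\le s\le a_-+\beta+\eps<\pi .
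\end{equation}

We claim that $z$ is fixed and $x=(s,z)$. Suppose that some $\eta'\in L$ of latitude $\pi-a_+$ is not on the meridian of $x$. Then $\pi-|s-a_+|=\angle(x,\eta')\le\pi-\beta$. Since $\beta\ge a_+$ and $s>0$, this gives $s\ge a_++\beta$. If $a_+>a_-$, this contradicts \eqref{eq:s} for small $\eps$. If $a_+=a_-=a$, then $\xi$ lies on the meridian of $\eta'$, as the two points are not antipodal. So
\[
\angle(x,\xi)=\min(s+a,\,2\pi-s-a)\ge\min(\beta+2a,\,\pi/2),
\]
which contradicts \eqref{eq:x} for small $\eps$. Thus $\eta$ and $g\eta$ both lie on the meridian of $x$, and the claim follows.

By (F3) and the choice of $s_1$, the function $\varphi(\cdot,z)$ increases with slope $1$ after $s_1$, until it takes the value $\pi$ at $s_1+\beta$. Being $1$-Lipschitz, it exceeds $\pi-\beta$ at all latitudes in $(s_1,s_1+2\beta)$. Hence $s\ge s_1+2\beta$, and \eqref{eq:s} gives $2s_1+a_+\le a_-+\eps$. Letting $\eps\to0$, we conclude that $s_1=0$ and $a_+=a_-=\beta$. Call this common value $a$. Then $\xi=(a,z)$, and
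\[
\varphi(0,z)=\pi-a,\qquad\varphi(a,z)=\pi,\qquad\varphi(2a,z)\le\pi-a .
\]

Choose $\eta_1\in\Lambda$ with $\angle(\xi,\eta_1)>\pi-a$, and put $f(t)=\angle((t,z),\eta_1)$ for $t\in[0,2a]$. This function is positive. It is not convex, because $f(0),f(2a)\le\pi-a<f(a)$. By Lemma~\ref{lm:V} it takes the value $\pi$. As it is $1$-Lipschitz, it follows that $f(t)=\pi-|t-a|$. So $\xi$ and $\eta_1$ are antipodal, and $S(\xi,\eta_1)$ contains $(t,z)$ for all $t\in[0,2a]$.

If no line joined $\xi$ to $\eta_1$, the point $w$ of Lemma~\ref{lm:lines}(b) would be at distance exactly $\pi/2$ from $\xi$. The function $t\mapsto\angle((t,z),w)$ would then have a local maximum $\pi/2$ at $t=a$, contrary to Lemma~\ref{lm:V}. So there is such a line, and $g^+$ lies in the boundary of its parallel set. The ray $c([0,\infty))$ therefore stays at bounded distance from this parallel set.

Consequently there are lines from $g^{-n}\eta_1$ to $g^{-n}\xi=\xi$ that meet a fixed ball for all $n\ge0$. A limit of these lines joins $\xi$ to an accumulation point of $g^{-n}\eta_1$, which lies in $L$ by Lemma~\ref{lm:retract}(a). This point is antipodal to $\xi$, so it has latitude $\pi-a$. We have reached a contradiction.
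\end{proof}

\begin{lm}\label{lm:allpi}
We have $\varphi\equiv\pi$.
\end{lm}

\begin{proof}
Suppose that $\min\varphi=\pi-\beta$ with $\beta>0$, and let $A$ be the set where the minimum is attained. By Lemma~\ref{lm:Q}, $\beta<\pi/2$. Let $\xi,\eta\in L$ be antipodal, of latitudes $a<\pi/2$ and $\pi-a$.

Consider the unit speed geodesics $[0,\pi]\to\Sigma$ from $\xi$ to $\eta$. If $a=0$, these are the meridians. Otherwise there are two of them, one through each pole. Two distinct such geodesics $\sigma,\sigma'$ form a round circle, so
\begin{equation}\label{eq:circle}
\angle(\sigma(\theta),\sigma'(t))=\pi-|\theta+t-\pi| .
\end{equation}

By (F1), for each $\theta\in[\beta,\pi-\beta]$ there is such a geodesic $\sigma_\theta$ with $\sigma_\theta(\theta)\in A$. Similarly, for each $t\in(0,\pi)$ there is one, $\sigma_t'$, with $\sigma_t'(t)\in\Lambda$. All angles between points of $A$ and points of $\Lambda$ are at most $\pi-\beta$. So \eqref{eq:circle} gives $\sigma_\theta=\sigma_t'$ whenever $|\theta+t-\pi|<\beta$. By connectedness, all these geodesics coincide with a single $\sigma$. Thus $\sigma\subseteq\Lambda$ and $\sigma([\beta,\pi-\beta])\subseteq A$.

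After possibly inverting $g$ and exchanging $\xi$ and $\eta$, we may assume that $\sigma(t)=(a+t,z)$ for $t\le\pi-a$. The function $\varphi$ is constant on the arc $\sigma([\beta,\pi/2])$ of the meridian $z$. So $gz\ne z$ by (F3). Since $g\sigma\subseteq\Lambda$, the set $\Lambda$ contains the point $(\max(a,\pi-a-\beta),gz)$. Its angle to $\sigma(\beta)=(a+\beta,z)\in A$ is either $\pi$ or $2\pi-2a-\beta$. Both numbers exceed $\pi-\beta$, a contradiction.
\end{proof}

By Lemma~\ref{lm:allpi} and (F2), both poles lie in $L$. By (F1), the set $L$ then has points of every latitude. For $z\in\partial Y$ put
\[
T_z=\{s\in[0,\pi]:(s,z)\in\Lambda\}.
\]
These sets are closed, they cover $[0,\pi]$, and $T_{gz}=T_z$.

\begin{lm}\label{lm:arc}
Let $\delta_*>0$. After possibly replacing $g$ by $g^{-1}$, one of the following holds.
\begin{enumerate}[(a)]
\item For some fixed meridian $z$, the set $T_z$ contains a nonempty open interval $I\subseteq(0,\delta_*)$.
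\item For some meridian $z$ that is not fixed, the set $T_z$ contains an interval $I=(0,s_0)$ with $s_0>0$.
\end{enumerate}
\end{lm}

\begin{proof}
Call $s\in T_z\cap(0,\pi)$ \emph{opposed} if there are points $\eta_k\in L$, not on the meridian $z$, whose latitudes $s_k$ tend to $\pi-s$. If $s$ is not opposed, then all points of $L$ with latitude near $\pi-s$ lie on $z$. In that case $z$ is fixed, and $T_z$ contains a neighbourhood of $\pi-s$.

If $s$ is opposed, we claim that
\begin{equation}\label{eq:refl}
s-t\in T_z\quad\text{or}\quad s+t\in T_z\qquad\text{for all }0<t<\min(s,\pi-s).
\end{equation}
Indeed, (F1) gives a point of $L$ within $t$ of $(s,z)$ and within $\pi-t$ of $\eta_k$. By \eqref{eq:sigma}, it has the form $(s+t_k,z)$ with $|t_k|\le t$ and $|s+t_k+s_k-\pi|\ge t$. So $|t_k|\to t$, which proves \eqref{eq:refl}. One of two closed sets covering an interval has nonempty interior, so in this case $T_z$ contains an open interval inside $(0,2s)$.

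Now take $0<s<\min(\delta_*/2,\pi)$ and $z$ with $s\in T_z$. Whether or not $s$ is opposed, $T_z$ contains an open interval within $\delta_*$ of $0$ or of $\pi$. If $z$ is fixed, we have (a).

If $z$ is not fixed, then every point of $T_z\cap(0,\pi)$ is opposed. Let $J$ be a nondegenerate component of $T_z$, and suppose that $J\subseteq(0,\pi)$. Choose two points of $(0,\pi)\setminus T_z$, one on each side of $J$, so close to $J$ that their midpoint lies in $J$. They violate \eqref{eq:refl}. So $J$ contains $0$ or $\pi$, and we have (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemmas~\ref{lm:allpi} and~\ref{lm:01}, each point of $\partial X$ is antipodal to almost every $\eta\in\Lambda$. Applying this to a countable dense subset of a given meridian, we see that almost every $\eta$ is antipodal to all points of that meridian. Also, $E(\xi,\eta)\ne\emptyset$ for all $\xi,\eta\in\Lambda$, by Proposition~\ref{pr:nogap}.

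By Lemma~\ref{lm:cent} there is $R_0$ such that the centraliser of $g$ moves every point of $\Min(g)$ into $B(o,R_0)$. Let $\delta_*$ be the smaller of the constants $\delta_0(R_0)$ given by Proposition~\ref{pr:flip} for $g$ and for $g^{-1}$, and apply Lemma~\ref{lm:arc}. In both cases we produce the situation excluded by Proposition~\ref{pr:flip}.

\emph{Case (a).} Choose $\delta\in I$, and choose $\eta\in\Lambda$ antipodal to all points of the meridian $z$. Let $r$ be the ray from $o$ to $(\delta,z)$. It lies in the half-plane $\Pi=\R\times[y_0,z)\subseteq\Min(g)$. Take $k_n$ centralising $g$ with $k_nr(n)\in B(o,R_0)$, and put $\eta_n=k_n\eta$ and $z_n=k_nz$. Conditions (ii) and (iii) hold for $\eta$ and $z$, and hence for their translates $\eta_n$ and $z_n$.

Along a subsequence, $k_n\Pi$ converges to a flat $\R\times\gamma$, where $\gamma$ meets $B(y_0,R_0)$ and $z_n\to\gamma^+$. The rays $k_nr$ converge to a line from $(\pi-\delta,\gamma^-)$ to $(\delta,\gamma^+)$. We may assume that $\eta_n\to\eta'$. The slope of $b_\eta$ along $r$ tends to $1$, so $b_{\eta'}$ has slope $1$ along the limit line. By \eqref{eq:slope}, $\eta'=(\pi-\delta,\gamma^-)$. So (i) holds as well.

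\emph{Case (b).} Choose disjoint closed neighbourhoods $U$ of $z$ and $U'$ of $gz$ in $\partial Y$. To a point $z'\in\partial Y$ assign $\hat z'=gz$ if $z'\in U$, and $\hat z'=z$ otherwise. The pairs $(z',\hat z')$ lie in a compact set of distinct pairs. By Lemma~\ref{lm:vis}(a), each of them is joined by a line meeting a fixed ball $B(y_0,R_0')$.

Choose $\delta\in I$ with $\delta<\delta_0(R_0')$, and then $z'$ with $(\pi-\delta,z')\in\Lambda$. Let $\gamma$ be a line from $z'$ to $\hat z'$ meeting $B(y_0,R_0')$, and put $z_n=\hat z'$ for all $n$. A set of full measure is dense in $\Lambda$. So there are points $\eta_n\in\Lambda$, antipodal to all points of the meridian $\hat z'$, with $\eta_n\to(\pi-\delta,z')$. Since $I\subseteq T_z=T_{\hat z'}$, conditions (i)--(iii) hold.

Both cases are impossible. Hence $H$ has a finite orbit in $\partial X$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:A} and the corollaries}\label{sec:A}

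We need three known results.

\begin{enumerate}[(1)]
\item Amenable subgroups of CAT$(0)$ groups are virtually abelian \cite{AB}.
\item Every infinite CAT$(0)$ group has an element of infinite order \cite{Swe}.
\item A group acting properly on a proper CAT$(0)$ space and containing a rank one isometry is virtually cyclic or acylindrically hyperbolic. In the latter case it contains a nonabelian free group \cite{Sis,Osi}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $g\in H$ have infinite order and rank at most two. Suppose that $H$ is not virtually abelian and has no nonabelian free subgroup. By (1), $H$ is nonamenable. We may replace it by a finitely generated nonamenable subgroup containing $g$. By Theorem~\ref{thm:B}, we may pass to a subgroup of finite index that fixes a point $x\in\partial X$. In doing so we replace $g$ by a power, which has the same parallel set $P=\R\times Y$.

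The displacement of each generator of $H$ is bounded along a ray to $x$. By Lemma~\ref{lm:cent}, the centraliser of $H$ in $\Gamma$ acts geometrically on an unbounded closed convex set. By (2) it contains an element $f$ of infinite order.

Write $\Min(f)=\R\times X'$, and let $Z$ be the centraliser of $f$ in $\Gamma$. The group $Z$ acts on the factor $\R$ by translations, and $Z/\langle f\rangle$ acts geometrically on $X'$, by Lemma~\ref{lm:cent} and \cite[II.6.8, II.6.10]{BH}. The image $H'$ of $H$ in $Z/\langle f\rangle$ is nonamenable. It has no nonabelian free subgroup, since such a subgroup would lift to $H$.

Suppose first that $g$ fixes a point of $X'$. Then all axes of $f$ are parallel to an axis of $g$, so $X'$ embeds isometrically in $Y$. Hence $X'$ contains no flat, and $Z/\langle f\rangle$ is word hyperbolic by the Flat Plane Theorem \cite[III.H.1.5]{BH}. But nonamenable subgroups of hyperbolic groups contain nonabelian free groups, a contradiction.

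Otherwise $g$ has an axis $c'$ in $X'$, and it acts on the flat $\R\times c'$ by a translation. If $c'$ bounded a flat half-plane $\Pi'$, then $\R\times\Pi'$ would be a union of lines parallel to an axis of $g$. So $Y$ would contain a flat half-plane, contrary to the assumption on the rank. Thus $g$ is a rank one isometry of $X'$, and (3) applied to $H'$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The lift of the closed geodesic is an axis of an element $g\in H$. Its parallel set $P=\R\times Y$ is convex, and each flat strip bounded by the axis gives a parallel Jacobi field. So $\dim P\le2$, and $Y$ is a point or an interval, possibly unbounded. Hence $g$ has rank at most two, and Theorem~\ref{thm:A} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
In view of Theorem~\ref{thm:A} and (1), it remains to see that a nonamenable subgroup $H$ has an element of infinite order. This is due to Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW}. For completeness we deduce it from Section~\ref{sec:rw}.

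Take pairwise antipodal $\xi,\eta,p\in\Lambda$, and a sequence $(h_n)$ in $H$ of type $(\xi,\eta)$. By Lemma~\ref{lm:pi} and induction on $k$, we have $h_n^kp\to\xi\ne p$ for every $k\ge1$. So the orders of the $h_n$ tend to infinity. Finite subgroups of $\Gamma$ have bounded order \cite[II.2.8]{BH}, so $h_n$ has infinite order for large $n$.
\end{proof}

\end{document}
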